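\documentclass[12pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\CPb}{\overline{\mathbb{C}P}{}^{2}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\wt}{\widetilde}
\def\dfn#1{{\em #1}}

\title[Genus two Lefschetz fibrations]{Genus two Lefschetz fibrations \\ with homeomorphic total spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many simply connected genus two Lefschetz fibrations whose total spaces are homeomorphic but not symplectically deformation equivalent. With fundamental group of order four, we find infinitely many that are homeomorphic but not diffeomorphic.
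\end{abstract}

\maketitle

\section{Introduction}

A Lefschetz fibration over $S^2$ gives its total space a symplectic structure, and one would like to know how many symplectic manifolds arise once the genus and the number of singular fibers are fixed. All our fibrations are relatively minimal. Two symplectic manifolds are \dfn{deformation equivalent} if, after identifying them by a diffeomorphism, their forms are joined by a path of symplectic forms.

In genus one the fibration is determined by the number of singular fibers \cite{Moishezon}. In genus two, Siebert and Tian \cite{SiebertTian} proved that a fibration with irreducible fibers and transitive monodromy is holomorphic. Finiteness fails when reducible fibers are allowed, as Ozbagci and Stipsicz \cite{OzbagciStipsicz} and Smith \cite{Smith} showed by taking twisted fiber sums of Matsumoto's fibration \cite{Matsumoto}. Their examples are told apart by first homology. Baykur and Korkmaz \cite{BaykurKorkmaz} later found simply connected genus two fibrations on exotic copies of a number of small manifolds. This leaves the question of whether finiteness holds in genus two for simply connected fibrations, or within a fixed homeomorphism type.

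In higher genus it does not. Fintushel and Stern \cite{FS04} showed that knot surgery on $E(n)$ along a fibered knot of genus $g$ carries a fibration of genus $2g+n-1$, and for $g\geq 2$ this gives infinite exotic families. But the fiber has genus two only for the trefoils and the figure eight knot. More recently Lee and Serv\'an \cite{LeeServan} used the Torelli group to produce infinitely many inequivalent fibrations on homeomorphic simply connected manifolds. They distinguish the fibrations rather than the total spaces, and they use the Johnson homomorphism, which vanishes in genus two. We show that both finiteness statements fail in genus two.

\begin{thm}\label{thm:main}
There are infinitely many genus two Lefschetz fibrations $X_i\to S^2$, each with sixteen singular fibers and with a symplectic form $\omega_i$ making the fibers symplectic, such that every $X_i$ is homeomorphic to $\CP^2\#9\CPb$ and no two of the $(X_i,\omega_i)$ are deformation equivalent.
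\end{thm}

\begin{thm}\label{thm:smooth}
Let $G$ be $\Z/4$ or $\Z/2\oplus\Z/2$. There are infinitely many genus two Lefschetz fibrations over $S^2$, each with sixteen singular fibers, whose total spaces have fundamental group $G$ and are homeomorphic but pairwise non-diffeomorphic.
\end{thm}

Both families are twisted fiber sums of two copies of Matsumoto's fibration. In the first we keep the homeomorphism type fixed by twisting in the Torelli group, as in \cite{LeeServan}. The manifolds of Theorem~\ref{thm:main} all have the same Seiberg--Witten invariants (Remark~\ref{rem:SW}), so another invariant is needed. We count pseudoholomorphic tori modulo two, separately for each smooth type of embedding. The hyperelliptic involution pairs off all of the tori except the one that it fixes pointwise. Hence the symplectic manifold remembers this torus, and the Burau representation shows that infinitely many complements occur. The analysis behind the count is due to Taubes \cite{TaubesCount}, and the correspondence between tori and periodic orbits is that of Ionel and Parker \cite{IonelParker}. For Theorem~\ref{thm:smooth} the same parity argument produces basic classes on a double cover. Covers were used to distinguish symplectic manifolds in \cite{FS99}.

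We do not know whether the manifolds in Theorem~\ref{thm:main} are diffeomorphic. Either they give infinitely many smooth structures on $\CP^2\#9\CPb$ with the same nonzero Seiberg--Witten invariants, or one of them carries infinitely many inequivalent symplectic structures.

\section{Kummer constructions and Lefschetz fibrations}

\subsection{The manifolds $X(\sigma_0,\sigma_1)$}
Let $\Sigma$ be a closed connected surface with an area form $\beta$. Let $\sigma_0,\sigma_1$ be area preserving involutions of $\Sigma$, each with a finite nonempty fixed set, and put $\psi=\sigma_1\sigma_0$. Let $\Gamma$ be the group of maps $z\mapsto\pm z+\lambda$ of $\C$, with $\lambda\in\Z+i\Z$. It acts on $\C\times\Sigma$ through the generators
\[
(z,p)\mapsto(z+1,p),\qquad (z,p)\mapsto(-z,\sigma_0p),\qquad (z,p)\mapsto(i-z,\sigma_1p).
\]
Translation by $i$ then acts on $\Sigma$ by $\psi$. Write $z=s+it$. Choose complex structures $j_t$ on $\Sigma$, compatible with $\beta$ and constant for $t$ near $\frac12\Z$, with $j_{-t}=\sigma_0^*j_t$ and $j_{1-t}=\sigma_1^*j_t$. The form $ds\wedge dt+\beta$ and the almost complex structure $i\oplus j_t$ descend to the orbifold $(\C\times\Sigma)/\Gamma$. Its singular points are of type $\C^2/\pm1$, and the structure is K\"ahler near them. Resolving each one by a $(-2)$--sphere gives a symplectic manifold
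\[
X=X(\sigma_0,\sigma_1)
\]
with a compatible almost complex structure $J_0$ and a $J_0$--holomorphic map to $\C/\Gamma=S^2$ with generic fiber $\Sigma$. We write $K$ for the canonical class and identify $H^2$ with $H_2$. The manifold is the union of the pieces $X^0=\{|t|\le\frac14\}$ and $X^1=\{|t-\frac12|\le\frac14\}$, which meet in the copy of $S^1\times\Sigma$ at $t=\frac14$.

Suppose $p$ lies on a finite $\psi$--orbit $P$ with $r$ elements. The image of $\C\times\{p\}$ determines a closed $J_0$--holomorphic curve in $X$, which we call \dfn{horizontal} of \dfn{period} $r$. It depends only on the set $P\cup\sigma_0P$, and distinct horizontal curves are disjoint. There are two kinds.
\begin{itemize}
\item If $\sigma_0P\ne P$, the stabilizer of $p$ in $\Gamma$ is $\Z+ri\Z$. The curve is an embedded torus of square zero, missing the $(-2)$--spheres and meeting the fiber $2r$ times. We call it a \dfn{horizontal torus}.
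\item If $\sigma_0P=P$, then $P$ contains a fixed point of $\sigma_0$ or $\sigma_1$. The curve meets the fiber $r$ times and meets some of the $(-2)$--spheres.
\end{itemize}
Each $(-2)$--sphere meets at most one horizontal curve, and does so once and transversely.

\begin{lem}\label{lem:pi1}
Let $W\subset\Sigma$ be a finite, possibly empty, set on which $\sigma_0$ and $\sigma_1$ act freely. Let $R$ be the union of the horizontal tori through $W$ and put $\Sigma^\circ=\Sigma\setminus W$. Then $\pi_1(X\setminus R)$ is the pushout of
\[
\pi_1(\Sigma^\circ/\sigma_0)\longleftarrow\pi_1(\Sigma^\circ)\longrightarrow\pi_1(\Sigma^\circ/\sigma_1).
\]
\end{lem}
\begin{proof}
Collapsing the $(-2)$--spheres does not affect fundamental groups. After doing so, $X^k\setminus R$ retracts onto the quotient of $S^1\times\Sigma^\circ$ by $(s,p)\mapsto(-s,\sigma_kp)$. This space maps to $\Sigma^\circ/\sigma_k$ with a section. The fibers are circles, except over the fixed points of $\sigma_k$, where they are intervals. So the circle is null-homotopic and the map is an isomorphism on $\pi_1$. Now apply van Kampen's theorem.
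\end{proof}

\subsection{Holomorphic curves in $X(\sigma_0,\sigma_1)$}
A \dfn{holomorphic cycle} is a finite sum of irreducible holomorphic curves with positive multiplicities. The \dfn{normal operator} of an embedded holomorphic curve is the linearized Cauchy--Riemann operator on its normal bundle. For a torus of square zero it has index zero, so the torus is regular exactly when this operator is injective.

\begin{lem}\label{lem:curves}
Let $n$ be $1$ or $3$. Suppose that the fixed points of $\psi^n$ are nondegenerate and that none of them is fixed by $\sigma_0$ or $\sigma_1$.
\begin{enumerate}
\item There are finitely many horizontal tori of period $r$ dividing $n$. The normal operator of such a torus is injective, and remains so on any connected cover of degree $n/r$.
\item Let $Z$ be a $J_0$--holomorphic cycle homologous to a horizontal torus of period $n$. If $n=3$ assume that $Z$ is connected. Then $Z=(n/r)\,C$ for a horizontal torus $C$ of period $r$ dividing $n$.
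\end{enumerate}
\end{lem}
\begin{proof}
(1) Finiteness follows from nondegeneracy. Consider the torus through $p$, or a cover as in the statement. It is the quotient of $\C$ by a lattice containing $ni$. An element of the kernel is a map $\xi\colon\C\to T_p\Sigma$, equivariant for this lattice, with $\partial_t\xi=j_t\partial_s\xi$. The form $\xi^*\beta_p$ is nonnegative, and it is exact on the torus with primitive $\frac12\beta_p(\xi,d\xi)$. Hence it vanishes and $\xi$ is constant. Then $\xi$ is fixed by $d\psi^n$, so $\xi=0$.

(2) The form $\beta$ defines a real cohomology class on the orbifold, and hence on $X$. Since $\beta$ is nonnegative on complex lines and vanishes only on those tangent to $\C$, this class is positive on every irreducible $J_0$--curve except the horizontal curves and the $(-2)$--spheres. It vanishes on $Z$, so only these exceptional cases occur in $Z$. Also $Z\cdot E=0$ for each $(-2)$--sphere $E$.

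It follows that each connected component of $Z$ contains exactly one horizontal curve $C$. Let $m$ be its multiplicity and $r$ its period. If $C$ meets a sphere $E$, then $Z\cdot E=0$ shows that $m$ is even. So for either kind of $C$, the component meets the fiber in a positive multiple of $2r$ points. The total is $2n$. Thus $Z$ is connected also when $n=1$, and $r$ divides $n$. The hypothesis now excludes curves of the second kind.
\end{proof}

\subsection{Genus two fibrations}
Let $F$ be a surface of genus two with an area form, and let $\iota$ be an area preserving involution whose fixed set $W$ has six points. Call an area preserving involution $\sigma$ \dfn{bielliptic} if it commutes with $\iota$ and has two fixed points. With an invariant complex structure we can then write
\[
F=\{y^2=(x^2-a_1)(x^2-a_2)(x^2-a_3)\},\qquad \sigma(x,y)=(-x,-y),
\]
with $\iota(x,y)=(x,-y)$ and the $a_k$ distinct and nonzero. So $F/\sigma$ is a torus, $\sigma$ acts freely on $W$, and $\iota\sigma$ is also bielliptic. The set $A(\sigma)=\Fix(\sigma)\cup\Fix(\iota\sigma)$ has four points, none in $W$.

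Let $\sigma_0,\sigma_1$ be bielliptic. We always take the $j_t$ to be $\iota$--invariant, so that $\iota$ acts $J_0$--holomorphically on $X(\sigma_0,\sigma_1)$. The next lemma is essentially Matsumoto's: each $X^k$ is the exterior of a fiber in his fibration on $(T^2\times S^2)\#4\CPb$ \cite{Matsumoto}.

\begin{lem}\label{lem:LF}
The manifold $X(\sigma_0,\sigma_1)$ has a genus two Lefschetz fibration with symplectic fibers, with twelve irreducible and four reducible singular fibers. Its Euler characteristic is $12$ and its signature is $-8$.
\end{lem}
\begin{proof}
The map $X\to S^2$ has four singular fibers and is holomorphic near them. Center $z$ at one of them and put $u=z^2$, $v=zx$ and $w=z^3y$. Over a small $u$--disk $\Delta$, the manifold $X$ is the minimal resolution of the double cover of $\Delta\times\CP^1$ given by
\[
w^2=\prod_{k=1}^3\bigl(v^2-a_k(u+\epsilon v)\bigr)
\]
with $\epsilon=0$. Indeed, both are relatively minimal smooth models of the same family of curves.

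For small $\epsilon$ the only singular point of this surface is the origin. It is simple elliptic of degree one, and the substitution $u'=u+\epsilon v$ shows that it does not depend on $\epsilon$. So the resolutions form a smooth family. For $\epsilon\neq0$ the fiber over $u=0$ consists of two elliptic curves meeting once transversely. The fibers over $u=-\epsilon^2a_k/4$ are irreducible with one node, and all other fibers are smooth.

Trivialize the family smoothly, preserving fibers near $\partial\Delta$, and glue it into $X$. For small $\epsilon$ the new fibers are symplectic, since taming is an open condition. The Euler characteristic is $16-4$, and Matsumoto's formula \cite{Matsumoto} gives the signature $-(3\cdot12+4)/5$.
\end{proof}

Call a bielliptic pair \dfn{general} if the fixed points of $\psi^3$ are nondegenerate and none of them lies in $A(\sigma_0)\cup A(\sigma_1)$.

\begin{lem}\label{lem:general}
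Any bielliptic pair becomes general after $\sigma_1$ is conjugated by the time one map $h$ of a suitable $\iota$--equivariant Hamiltonian isotopy.
\end{lem}
\begin{proof}
Suppose $\psi^3p=p$. If $p\in A(\sigma_0)$ then $\sigma_0\sigma_1p\in A(\sigma_1)$, and likewise with the indices exchanged. So the second condition holds once $\sigma_1A(\sigma_0)$ and $\sigma_0A(\sigma_1)$ are disjoint. First move $A(\sigma_1)$ off $A(\sigma_0)$. For $p\in A(\sigma_0)$, the point $\sigma_1p$ then lies outside $\{p,\iota p\}\cup W\cup A(\sigma_1)$. A map $h$ supported near $\sigma_1p$ and $\iota\sigma_1p$ therefore moves $\sigma_1p$ in any direction we like and leaves $A(\sigma_1)$ unchanged. This removes the finitely many coincidences one at a time.

Now let $P$ be a $\psi$--orbit with one or three elements. An involution preserving $P$ fixes a point of it. Hence the orbits $\sigma_0P=\sigma_1P$ and $\iota\sigma_0P$ are disjoint from $P$, and so is $\iota P$ unless $P\subset W$. If $h$ is supported near $q$ and $\iota q$ for some $q\in P$, it follows that near $P$ the map $\psi$ is replaced by $h\psi$. For $q\notin W$, the map $h$ is unconstrained near $q$. For $q\in W$ it fixes $q$, but its derivative is unconstrained because $d\iota_q=-1$. So the usual transversality argument for periodic points of area preserving maps \cite{Robinson} applies. We use it first for the points of $W$ and the fixed points of $\psi$, and then for the remaining points of period three.
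\end{proof}

The isotopy fixes $W$, so it changes neither the smooth manifold $X$ nor the smooth embedding of the horizontal tori through $W$. We may therefore do topological calculations before making a pair general.

All of our examples start from the following model. Let $F_1$ be $\R^2/\Z^2$ with a small round disk about the origin removed, and let $F_2$ be a second copy. Glue their boundaries by a reflection to obtain $F$. Let $\iota$ be $-1$ on each half, and let $\sigma$ exchange the halves by the identity map. Then $\sigma$ is bielliptic and $W$ consists of the three half periods on each side. The Dehn twists about the circles $\{x=\frac12\}$ and $\{y=\frac12\}$ in $F_1$ can be chosen area preserving and $\iota$--equivariant. Let $\phi$ be a product of these twists and their inverses, acting on $H_1(F_1)$ by $\Phi\in SL_2(\Z)$.

\begin{lem}\label{lem:model}
We have $\pi_1X(\sigma,\phi\sigma\phi^{-1})=\coker(\Phi-1)$ and $\pi_1X(\sigma,\phi\iota\sigma\phi^{-1})=\coker(\Phi+1)$. These groups are unchanged if the second involution is conjugated by an $\iota$--equivariant area preserving map acting trivially on $H_1(F)$.
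\end{lem}
\begin{proof}
The maps $\pi_1(F)\to\pi_1(F/\sigma_k)=\Z^2$ are onto. By Lemma~\ref{lem:pi1}, $\pi_1(X)$ is thus the quotient of $H_1(F)=H_1(F_1)\oplus H_1(F_2)$ by the kernels of the two maps to $H_1(F/\sigma_k)$. These kernels are $\{(\gamma,-\gamma)\}$ and $\{(\Phi\gamma,\mp\gamma)\}$.
\end{proof}

\section{Counting tori by their embedding type}
In this section $(X,\omega)$ is a closed simply connected symplectic 4--manifold whose canonical class $K$ is primitive and has square zero. We use the standard transversality and compactness theorems for holomorphic curves as found in \cite{McDuffSalamon}. The first two lemmas are the part of Taubes' analysis \cite{TaubesCount} that we need; see also \cite{Wendl}. We include their short proofs.

Let $C$ be an embedded $J$--holomorphic torus of square zero with normal operator $D$. Let $\wt C\to C$ be a connected triple cover, with deck group generated by $\tau$. The pulled back operator $\wt D$ splits as $D\oplus D'$, where $D'$ acts on the sections annihilated by $1+\tau+\tau^2$. Both summands have index zero. Call $C$ \dfn{$3$--rigid} if $D'$ is injective for every such cover.

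\begin{lem}\label{lem:limit}
If $J_n\to J$ and embedded $J_n$--holomorphic tori $C_n$ converge, as maps, to an unbranched triple cover of $C$, then $C$ is not $3$--rigid.
\end{lem}
\begin{proof}
For large $n$, the torus $C_n$ is the graph of a section $\xi_n\to0$ of the normal bundle pulled back to $\wt C$. As $C_n$ is embedded, $\xi_n\neq\tau^*\xi_n$. The two sections solve the same first order elliptic equation, so their difference solves a linear equation whose coefficients converge to those of $\wt D$. By the elliptic estimates, the normalized differences have a subsequence converging to a nonzero element of $\ker\wt D$. This element is annihilated by $1+\tau+\tau^2$.
\end{proof}

\begin{lem}\label{lem:rigid}
For a generic tame $J$, and for every $J$ in a generic path, all embedded $J$--holomorphic tori of square zero are $3$--rigid.
\end{lem}
\begin{proof}
By the Sard--Smale theorem it suffices to show that $\ker D'\ne0$ cuts out a submanifold of codimension two in the universal moduli space of embedded tori with a chosen triple cover.

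The normal bundle has degree zero, so by the similarity principle a nonzero element of $\ker\wt D$ has no zeros. Linearly independent elements are therefore pointwise independent, and $\dim_\R\ker\wt D\le2$. Suppose $\ker D'\neq0$. Then the kernel and cokernel of $D'$ are both the real irreducible representation of $\Z/3$ of dimension two. A nearby operator has a kernel exactly when the induced equivariant map between these two spaces vanishes, and this is two real equations.

By varying the normal derivative of $J$ along $C$ we can add an arbitrary real bundle map $a$ to $D$. If the two equations were not transverse, there would be nonzero $\eta\in\ker D'$ and $\nu\in\ker(D')^*$ with $\int_{\wt C}\langle\nu,a\eta\rangle=0$ for every $a$. This means that
\[
\sum_{j=0}^2\nu(\tau^jx)\otimes\eta(\tau^jx)=0\qquad\text{for all }x\in\wt C.
\]
The three vectors $\eta(\tau^jx)$ sum to zero and any two are independent. So the three vectors $\nu(\tau^jx)$ are equal. They also sum to zero, which gives $\nu=0$, a contradiction.
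\end{proof}

Let $\mathcal M(J)$ be the set of embedded connected $J$--holomorphic tori in the class $3K$.

\begin{prop}\label{prop:invariant}
For generic tame $J$ the set $\mathcal M(J)$ is finite. For each diffeomorphism type of pairs, the parity of the number of $C\in\mathcal M(J)$ for which $(X,C)$ has that type depends only on the deformation class of $\omega$.
\end{prop}
\begin{proof}
Given a path $\omega_t$, choose a generic path $J_t$ tamed by it. The union of the $\mathcal M(J_t)$ is a $1$--manifold with boundary at the ends of the path, and the tori along any component of it are smoothly isotopic. So we only need to prove compactness. The same argument gives finiteness for a single generic $J$.

A sequence in this space has a subsequence converging to a $J_t$--holomorphic stable map of arithmetic genus one. Write its image as $\sum m_jC_j$, where $C_j$ is a simple curve of geometric genus $g_j\le1$. The index $2(g_j-1-K\cdot C_j)$ is at least $-1$ and is even, so $K\cdot C_j\le g_j-1\le0$. Since $\sum m_jK\cdot C_j=3K^2=0$, every $g_j$ equals one. Thus exactly one component of the domain is nonconstant, and it is a smooth torus. By stability there are no other components.

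The limit is therefore an unbranched cover, of some degree $m$, of a simple torus $C$ with $m[C]=3K$. The adjunction formula shows that $C$ is embedded, and $m$ is $1$ or $3$ because $K$ is primitive. Lemmas~\ref{lem:limit} and~\ref{lem:rigid} exclude $m=3$.
\end{proof}

\section{Simply connected fibrations}
Call a general bielliptic pair \dfn{admissible} if $X=X(\sigma_0,\sigma_1)$ is simply connected and $\sigma_0,\sigma_1$ generate a transitive group of permutations of $W$. Then $W$ determines a single horizontal torus $R$, of period three, which $\iota$ fixes pointwise.

By Lemma~\ref{lem:LF} we have $b^+=1$, $b^-=9$ and $K^2=0$. The intersection form is odd by Rokhlin's theorem, so $X$ is homeomorphic to $\CP^2\#9\CPb$ by Freedman's theorem \cite{Freedman}. Adjunction gives $K\cdot F=2$, and $K$ is not divisible by two, so $K$ is primitive. Also $R\cdot R=K\cdot R=0$. Since $b^+=1$, the classes $[R]$ and $K$ are proportional, and $R\cdot F=6$ gives
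\[
[R]=3K.
\]

\begin{prop}\label{prop:remember}
If the symplectic manifolds $X$ and $X'$ associated to two admissible pairs are deformation equivalent, then $(X,R)$ is diffeomorphic to $(X',R')$.
\end{prop}
\begin{proof}
We show that $(X,R)$ is the only type with an odd count in Proposition~\ref{prop:invariant}.

Let $J_n\to J_0$ and $C_n\in\mathcal M(J_n)$. By Gromov compactness and Lemma~\ref{lem:curves}(2), a subsequence converges to a stable map whose image is a horizontal torus of period three, or three times one of period one. As before, the domain must be a smooth torus. The second case is then excluded by Lemmas~\ref{lem:curves}(1) and~\ref{lem:limit}. The horizontal tori of period three are regular and finite in number. So for $J$ near $J_0$, the implicit function theorem matches $\mathcal M(J)$ bijectively with the horizontal tori of period three in the class $[R]$, and matched tori are isotopic.

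The diffeomorphism $\iota$ fixes the class $[R]$. It therefore permutes these horizontal tori, preserving their types. Suppose it preserves the torus given by $P\cup\sigma_0P$. Then $\iota$ or $\iota\sigma_0$ preserves the three element set $P$ and so fixes a point of it. The pair is general, so $\iota\sigma_0$ does not. Thus $P$ meets $W$ and the torus is $R$. All the other tori cancel in pairs.
\end{proof}

It remains to distinguish the pairs $(X,R)$. Let $\zeta=e^{2\pi i/3}$ and $\Lambda=\Z[\zeta,\frac16]$. This is a principal ideal domain in which $2$ and $1-\zeta$ are units. As $X$ is simply connected and $[R]$ has divisibility three, $H_1(X\setminus R)=\Z/3$. An isomorphism $\chi$ from this group to $\langle\zeta\rangle$ defines a local system, and we set
\[
N=H_1(X\setminus R;\Lambda_\chi).
\]
The other choice of $\chi$ gives the conjugate module. So the order of the torsion submodule of $N$, which is finite, is an invariant of $(X,R)$.

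Let $S=(F\setminus W)/\iota$, a sphere with six punctures, and let $S_k=S/\sigma_k$, a sphere with three punctures. On each of these surfaces take the character sending every positively oriented loop about a puncture to $\zeta$. These characters are compatible with the maps $S\to S_k$. They pull back to $F\setminus W$ and $(F\setminus W)/\sigma_k$, and by Lemma~\ref{lem:pi1} they define a nontrivial character of $\pi_1(X\setminus R)$, which we take to be $\chi$. Until the end of the next proof, homology has these twisted coefficients. All of the groups $H_0$ vanish, so $H_1(S)\cong\Lambda^4$ and $H_1(S_k)\cong\Lambda$. The maps $S\to S_k$ are onto on $\pi_1$, so they induce surjections
\[
\ell_k\colon H_1(S)\longrightarrow H_1(S_k)\cong\Lambda,\qquad k=0,1.
\]

\begin{lem}\label{lem:summand}
The cokernel of $(\ell_0,\ell_1)\colon\Lambda^4\to\Lambda^2$ is a direct summand of $N$.
\end{lem}
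\begin{proof}
Apply the Mayer--Vietoris sequence to the decomposition used in Lemma~\ref{lem:pi1}. It identifies $N$ with the cokernel of
\[
H_1(F\setminus W)\longrightarrow H_1\bigl((F\setminus W)/\sigma_0\bigr)\oplus H_1\bigl((F\setminus W)/\sigma_1\bigr).
\]
This map commutes with $\iota$. Since $2$ is a unit, it is the direct sum of its invariant and anti-invariant parts. By transfer, the invariant part is $(\ell_0,\ell_1)$.
\end{proof}

The mapping class group of $S$ acts, up to scalars, on $V=\operatorname{Hom}(H_1(S),\Lambda)$. This is the Burau representation at a cube root of unity, and we describe it explicitly. Write $\pi_1(S)=\langle x_1,\dots,x_6\mid x_1\cdots x_6\rangle$. An element of $V$ is a twisted first cohomology class. So, after exchanging $\zeta$ and $\bar\zeta$ if the conventions require it, it is an affine action in which $x_k$ is the rotation $u\mapsto\zeta u+(1-\zeta)b_k$, taken up to conjugation by translations. Hence
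\[
V=\Bigl\{b\in\Lambda^6:\ \sum_{k=1}^6\zeta^{k-1}b_k=0\Bigr\}\Big/\Lambda\cdot(1,1,1,1,1,1).
\]
The $k$th half twist replaces $(b_k,b_{k+1})$ by $((1-\zeta)b_k+\zeta b_{k+1},\,b_k)$. The product of three consecutive generators is a translation, and the Dehn twist about the corresponding curve conjugates those generators by it. Consider the curves surrounding the punctures $\{1,2,3\}$, $\{2,3,4\}$ and $\{3,4,5\}$, together with the image of the first curve under the third half twist. The twists about them act by
\[
T_j(b)=b+(1-\zeta)f_j(b)\,e_j,\qquad j=1,2,3,4,
\]
where
\begin{align*}
e_1&=(1,1,1,0,0,0), & f_1&=b_1+\zeta b_2+\zeta^2b_3,\\
e_2&=(0,1,1,1,0,0), & f_2&=b_2+\zeta b_3+\zeta^2b_4,\\
e_3&=(0,0,1,1,1,0), & f_3&=b_3+\zeta b_4+\zeta^2b_5,\\
e_4&=(1,1,1-\zeta,1,0,0), & f_4&=b_1+\zeta b_2+\zeta^2b_4.
\end{align*}
Let $\mathcal T$ be the group generated by $T_1^2,\dots,T_4^2$.

\begin{lem}\label{lem:burau}
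Let $p\equiv1\pmod3$ be a prime and let $\mathfrak p$ be a prime of $\Lambda$ over $p$. For any $\ell_0,\ell_1\in V$ that are nonzero modulo $\mathfrak p$, there is $T\in\mathcal T$ such that $\ell_0$ and $T\ell_1$ are linearly independent in $V$ but dependent in $V/\mathfrak pV$.
\end{lem}
\begin{proof}
A direct calculation gives
\[
\bigl(f_i(e_j)\bigr)=\begin{pmatrix}
0&-1&\zeta^2&-1\\
-\zeta^2&0&-1&-\zeta^2\\
1&-\zeta^2&0&1\\
-\zeta^2&-1&\zeta^2&0
\end{pmatrix}.
\]
The entries off the diagonal are units. So are the leading principal minors of sizes two, three and four, which are $-\zeta^2$, $2$ and $-\zeta$. In particular the $e_j$ form a basis of $V$.

We claim that $\mathcal T$ acts transitively on the lines in $V/\mathfrak pV$. Let $v$ be a nonzero vector in the span of $e_1,\dots,e_j$, with $j\ge2$. The $j$th minor shows that $f_i(v)\ne0$ for some $i\le j$. If $f_j(v)=0$, apply $T_i^2$ to make it nonzero. Since $\Lambda/\mathfrak p=\Z/p$ and
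\[
T_j^{2m}v=v+2m(1-\zeta)f_j(v)e_j,
\]
a suitable $m$ moves $v$ into the span of $e_1,\dots,e_{j-1}$. By induction $v$ can be moved to a multiple of $e_1$, proving the claim.

Choose $T$ so that $\ell=T\ell_1$ is proportional to $\ell_0$ modulo $\mathfrak p$. If the two are independent in $V$, we are done. Otherwise pick $j$ with $f_j(\ell)\ne0$. Then $\ell$ and $e_j$ are independent, because $f_j(e_j)=0$. So $T_j^{2p}\ell$ is independent of $\ell_0$, and it is congruent to $\ell$ modulo $\mathfrak p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In the model of Lemma~\ref{lem:model}, take $\Phi$ of trace one, and put $\sigma_0=\sigma$ and $\sigma_1=\phi\sigma\phi^{-1}$. Then $\det(\Phi-1)=1$, so $X$ is simply connected. Modulo two, $\Phi$ permutes the three half periods cyclically, so the action on $W$ is transitive.

Each of the four curves in $S$ considered above is covered by a separating curve in $F$. The Dehn twist about that separating curve can be chosen area preserving and $\iota$--equivariant. It fixes $W$ pointwise, acts trivially on $H_1(F;\Z)$, and covers the square of the twist in $S$. Let $g$ be any product of these four twists and their inverses. Replacing $\sigma_1$ by $g\sigma_1g^{-1}$ and applying Lemma~\ref{lem:general} gives an admissible pair. It has the same $\ell_0$, while $\ell_1$ is replaced by $T\ell_1$ up to a unit, and every $T\in\mathcal T$ occurs.

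Given a prime $p\equiv1\pmod3$, choose $T$ as in Lemma~\ref{lem:burau}. The cokernel of $(\ell_0,T\ell_1)$ is then finite and is nonzero modulo $\mathfrak p$. By Lemma~\ref{lem:summand}, the order of the torsion of $N$ is divisible by $p$. There are infinitely many such primes, so infinitely many diffeomorphism types of pairs $(X,R)$ occur. By Proposition~\ref{prop:remember}, infinitely many deformation classes occur. All of these manifolds are homeomorphic to $\CP^2\#9\CPb$, and Lemma~\ref{lem:LF} provides the fibrations.
\end{proof}

\begin{rem}\label{rem:SW}
The small perturbation Seiberg--Witten invariants of these manifolds are $\pm1$ on $\pm K$ and zero on all other classes. Indeed, let $c=2e-K$ be a basic class, so that $c^2\ge0$. By symmetry we may assume $c\cdot\omega<0$. The invariant is then the one in the symplectic chamber, so $e$ is zero or is represented by a $J_0$--holomorphic cycle \cite{TaubesBook, LiLiu}. Hence $e\cdot\omega\ge0$ and $e\cdot R\ge0$. The second inequality says that $c\cdot K\ge0$. As $b^+=1$ and $K\cdot\omega>0$, this forces $c$ to be a negative multiple of $K$. The first inequality then gives $c=-K$, where the invariant is $\pm1$ by Taubes' theorem.
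\end{rem}

\section{Exotic fibrations}
We now prove Theorem~\ref{thm:smooth}. We use the following case of Taubes' theorem \cite{TaubesBook}. Suppose a closed symplectic 4--manifold has $b^+>1$, and $e$ is a class with $e\cdot e=K\cdot e=0$. Then the Seiberg--Witten invariant of the spin$^c$ structure determined by $e$, whose Chern class is $2e-K$, is up to sign a weighted count of holomorphic cycles in the class $e$ for a generic compatible $J$. The cycles counted are sums of disjoint embedded curves with multiplicities, and a single curve of multiplicity one has weight $\pm1$.

Return to the model of Lemma~\ref{lem:model}. For $k\ge1$ let $\phi$ be the $k$th power of the Dehn twist about $\{y=\frac12\}\subset F_1$, and put
\[
\sigma_0=\sigma,\qquad\sigma_1=\phi\iota\sigma\phi^{-1},\qquad Y_k=X(\sigma_0,\sigma_1).
\]
Then $\pi_1(Y_k)$ is the cokernel of $\left(\begin{smallmatrix}2&\pm k\\0&2\end{smallmatrix}\right)$. This is $\Z/4$ for odd $k$ and $\Z/2\oplus\Z/2$ for even $k$.

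Let $\wt F_1$ be $\R^2/(\Z\times2\Z)$ with disks about $(0,0)$ and $(0,1)$ removed. Gluing two copies of it as before gives a double cover $\wt F\to F$ of genus three, with deck transformation $\delta$. The map $\sigma$ lifts to the involution $\wt\sigma$ exchanging the halves, and $\iota$ lifts to the involution $\kappa$ that is $-1$ on each half. The map $\phi$ lifts to the product $\wt\phi$ of the $k$th powers of the twists about $\{y=\frac12\}$ and $\{y=\frac32\}$ in $\wt F_1$. Put
\[
\wt\sigma_0=\wt\sigma,\qquad\wt\sigma_1=\wt\phi\kappa\wt\sigma\wt\phi^{-1},\qquad\wt Y_k=X(\wt\sigma_0,\wt\sigma_1).
\]
Each $\wt\sigma_j$ commutes with $\delta$ and $\kappa$, and fixes all four lifts of the fixed points of $\sigma_j$. So $\wt Y_k$ is an unbranched double cover of $Y_k$. It has $b_1=0$, Euler characteristic $24$ and signature $-16$, and hence $b^+=3$.

The fixed points of $\kappa$ are $p_1=(\frac12,0)$ and $p_2=(\frac12,1)$ in $\wt F_1$, together with their images under $\wt\sigma$. The involutions $\wt\sigma_0$ and $\wt\sigma_1$ agree on these points. So $p_1$ and $p_2$ determine two horizontal tori $R_1$ and $R_2$ of period one.

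\begin{lem}\label{lem:difference}
Modulo torsion, the class $[R_2]-[R_1]\in H_2(\wt Y_k;\Z)$ is nonzero and divisible by $k$.
\end{lem}
\begin{proof}
For a $1$--cycle $\gamma$ in $\wt F$, let $L(\gamma)$ be the class of $S^1\times\gamma$ at $t=\frac14$. Let $\eta$ be a $1$--chain missing the fixed points of $\wt\sigma_0$, and consider the image of $S^1\times[-\frac14,\frac14]\times\eta$ in the first half of $\wt Y_k$. Its boundary consists of $-S^1\times(\eta+\wt\sigma_0\eta)$ and the horizontal annuli through $\partial\eta$. The same holds in the second half with $\wt\sigma_1$ and the opposite sign on the first term. Therefore
\begin{equation}\label{eq:closed}
L(\gamma+\wt\sigma_j\gamma)=0\qquad\text{for every cycle $\gamma$ and $j=0,1$},
\end{equation}
and for paths $\eta,\eta'$ from $p_1$ to $p_2$ in the interior of $\wt F_1$,
\[
[R_2]-[R_1]=L(\eta+\wt\sigma_0\eta-\eta'-\wt\sigma_1\eta').
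\]
Take $\eta=\{x=\frac12,\ 0\le y\le1\}$ and $\eta'=\wt\phi\kappa\eta$. Then $\wt\sigma_1\eta'=\wt\sigma_0\eta$. The path $\kappa\eta$ crosses $a=\{y=\frac32\}$ once and misses $\{y=\frac12\}$. So
\[
[R_2]-[R_1]=L(v)\pm kL(a),
\]
where $v=\eta-\kappa\eta$ is the circle $\{x=\frac12\}$ in $\wt F_1$.

The $+1$ eigenspaces of $\sigma_0$ and $\sigma_1$ span $H_1(F;\Q)$, because $\Phi+1$ is invertible over $\Q$. By transfer and \eqref{eq:closed}, $L$ sends every $\delta$--invariant class to a torsion class. In particular $L(v)$ is torsion.

It remains to see that $L(a)$ is not torsion. The cycle $a-\delta a$ is homologous, up to sign, to a boundary circle of $\wt F_1$, which is nonseparating in $\wt F$. So there is a class $\gamma$ with $\delta\gamma=-\gamma$ and $\gamma\cdot a\ne0$. The quotient $\wt F/\wt\sigma_j$ is a torus, so the $+1$ eigenspace of $\wt\sigma_j$ has rank two and consists of classes transferred from $F$. Hence $\wt\sigma_j\gamma=-\gamma$ for both $j$. The product of $\gamma$ with an interval in the $t$ direction shows that $\gamma-\wt\sigma_j\gamma=2\gamma$ bounds in each half of $\wt Y_k$. The two chains form a closed class whose intersection number with $L(a)$ is $\pm2\,\gamma\cdot a\neq0$.
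\end{proof}

\begin{lem}\label{lem:basic}
The classes $2[R_1]-K$ and $2[R_2]-K$ are Seiberg--Witten basic classes of $\wt Y_k$.
\end{lem}
\begin{proof}
Make the pair $(\sigma_0,\sigma_1)$ general and lift the isotopy to $\wt F$. Choose the complex structures on $\wt F$ to be $\kappa$--invariant. Fixed points of $\wt\sigma_1\wt\sigma_0$ project to fixed points of $\psi$, so Lemma~\ref{lem:curves} applies to $\wt Y_k$ with $n=1$. Thus every $J_0$--holomorphic cycle in the class $[R_1]$ is a single regular horizontal torus of multiplicity one. By compactness and the implicit function theorem, the cycles for a generic $J$ near $J_0$ are precisely the perturbations of these finitely many tori. Each has weight $\pm1$.

The involution $\kappa$ fixes $[R_1]$ and so permutes the horizontal tori in this class. Suppose it preserves the torus given by $\{p,\wt\sigma_0p\}$. If $\kappa p=\wt\sigma_0p$, then $p$ projects to a fixed point of $\psi$ in $A(\sigma_0)$, which is impossible. So $\kappa p=p$, and the torus is $R_1$ or $R_2$. By Lemma~\ref{lem:difference} only $R_1$ lies in our class. The count is therefore odd, and Taubes' theorem applies. The same argument works for $R_2$.
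\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Consider all connected double covers of $Y_k$, and in each of them all non-torsion differences of two basic classes. This is a finite set of classes. Let $m(Y_k)$ be the largest of their divisibilities modulo torsion. This number is a diffeomorphism invariant, since the signature is nonzero and so diffeomorphisms preserve orientation. Lemmas~\ref{lem:difference} and~\ref{lem:basic} give $m(Y_k)\ge2k$. Hence the $Y_k$ with $k$ of a fixed parity realize infinitely many diffeomorphism types.

These manifolds have the same finite fundamental group and the same Euler characteristic. Hambleton and Kreck \cite{HambletonKreck} proved that closed oriented 4--manifolds with a given finite fundamental group and a given Euler characteristic fall into finitely many homeomorphism types. So infinitely many of our diffeomorphism types lie in one homeomorphism type. Lemma~\ref{lem:LF} again provides the fibrations.
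\end{proof}

\end{document}
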